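\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb{C}}\nc{\bU}{\mathbb{U}}\nc{\bV}{\mathbb{V}}\nc{\bM}{\mathbb{M}}
\nc{\cC}{\mathcal{C}}\nc{\cE}{\mathcal{E}}\nc{\cF}{\mathcal{F}}\nc{\cM}{\mathcal{M}}
\nc{\cO}{\mathcal{O}}\nc{\cV}{\mathcal{V}}\nc{\cD}{\mathcal{D}}
\nc{\fg}{\mathfrak{g}}\nc{\ft}{\mathfrak{t}}\nc{\fk}{\mathfrak{k}}\nc{\fq}{\mathfrak{q}}
\nc{\fp}{\mathfrak{p}}\nc{\fj}{\mathfrak{j}}\nc{\fm}{\mathfrak{m}}\nc{\fh}{\mathfrak{h}}
\nc{\hg}{\widehat{\mathfrak{g}}}\nc{\LG}{\check{G}}\nc{\bj}{\bar{\mathfrak{j}}}
\nc{\Bun}{\mathrm{Bun}}\nc{\Op}{\mathrm{Op}}\nc{\Hit}{\mathrm{Hit}}\nc{\Vac}{\mathrm{Vac}}
\nc{\Kos}{\mathrm{Kos}}\nc{\Ind}{\mathrm{Ind}}\nc{\Hom}{\mathrm{Hom}}\nc{\Ext}{\mathrm{Ext}}
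\nc{\Sym}{\mathrm{Sym}}\nc{\ad}{\mathrm{ad}}\nc{\gr}{\mathrm{gr}}\nc{\td}{\mathrm{d}}
\nc{\gmod}{\hg\text{-}\mathrm{mod}}\nc{\LD}{\mathrm{L}\Delta}

\begin{document}

\begin{abstract}
Let $G$ be a simply-connected simple group. We prove that every irreducible
$\LG$-connection on a smooth complex curve, with arbitrary irregular singularities,
is the eigenvalue of a nonzero Hecke eigensheaf with finite level structure at the punctures.
The level can be chosen as local geometric Langlands predicts. Its depth is the slope of the
connection, and at an irreducible isoclinic singularity it is the toral supercuspidal type
that Yi attached to that singularity. The main step is the faithful flatness of the
Beilinson--Drinfeld quantization over the scheme of opers with prescribed poles and
apparent singularities. As an application, we obtain a uniform method for identifying the
eigenvalues of rigid automorphic data and proving their physical rigidity.
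\end{abstract}

\title{Hecke eigensheaves for irregular connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hecke eigensheaves and ramification}
Let $G$ be a simply-connected simple group over $\bC$, with dual group $\LG$.
Let $X$ be a smooth projective connected curve and $S\subset X$ a nonempty finite set.
For an effective divisor $D$ with support $S$, let $\Bun_D$ be the stack of $G$-bundles on $X$
trivialized along $D$. A representation $V$ of $\LG$ defines a Hecke functor $H_V$
from $D$-modules on $\Bun_D$ to $D$-modules on $\Bun_D\times(X-S)$.
Given a $\LG$-connection $\sigma$ on $X-S$, a \emph{Hecke eigensheaf} with eigenvalue $\sigma$
is an object $\cF$ with isomorphisms
\[
H_V(\cF)\simeq\cF\boxtimes V_\sigma
\]
compatible with tensor products. The geometric Langlands program predicts that nonzero
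eigensheaves exist, and that the level structure they need at $x\in S$ is governed by the
formal type of $\sigma$ at $x$ \cite{FGLocal,FrRam}.

Without ramification, Beilinson and Drinfeld constructed eigensheaves for opers \cite{BD},
and the whole conjecture is now a theorem \cite{GLC}. F\ae rgeman constructed eigensheaves for
irreducible connections with regular singularities \cite{Fa}. For irregular connections,
Frenkel and Gaitsgory proposed to localize representations of the affine Kac--Moody algebra $\hg$
at the critical level \cite{FGLocal,FrRam}. The difficulty is to show that the result is not zero.
Zhu conjectured such a non-vanishing statement, see \cite{Zhu} and the appendix of \cite{CK}.
It has been checked for several rigid families on the projective line: the Frenkel--Gross
connection \cite{Zhu}, $\theta$-connections \cite{CY}, and Airy connections \cite{Yi}.
In each of them the connection is an oper away from $S$, and the automorphic side is known
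explicitly \cite{HNY,JKY}. To our knowledge there has been no existence theorem for irregular
connections in general.

On the local side, Yi \cite{Yi} attached to every irreducible isoclinic formal connection a
\emph{toral supercuspidal type} $(J,\phi)$. It consists of a compact open subgroup
$J\subset G[\![t]\!]$ and a character. It is natural to ask whether every global connection with such
a singularity is the eigenvalue of a $(J,\phi)$-equivariant eigensheaf. We answer both questions.

\subsection{Main results}
A connection is \emph{irreducible} if it has no horizontal reduction to a proper parabolic subgroup.

\begin{thm}\label{t:exist}
Let $\sigma$ be an irreducible $\LG$-connection on $X-S$, with arbitrary singularities at $S$.
If the multiplicities of $D$ are large enough, there is a nonzero coherent $D$-module $\cF$ on
$\Bun_D$ which is a Hecke eigensheaf on all of $X-S$ with eigenvalue $\sigma$.
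It is nonzero on every nonempty open substack, and its singular support lies in the global
nilpotent cone.
\end{thm}

Write $D=\sum n_xx$, and let $K_D=\prod_xK_{n_x}$ be the corresponding product of congruence
subgroups. The sheaf that we construct is weakly equivariant under $\prod_xG(\cO_x)/K_D$, so the Lie
algebra of this group acts on it by endomorphisms. For a subgroup $K=\prod_xK_x$ between $K_D$
and $\prod_xG(\cO_x)$, and a character $\psi$ of $\fk/\fk_D$, put
\begin{equation}\label{eq:FK}
\cF_{K,\psi}:=\cF\otimes^{\mathrm L}_{U(\fk/\fk_D)}\bC_\psi .
\end{equation}
This is a bounded $(K,\psi)$-equivariant complex with coherent cohomology. It is again a
Hecke eigensheaf with eigenvalue $\sigma$.

\begin{thm}\label{t:level}
Let $\nu_x$ be the slope of $\sigma$ at $x$. For each $x\in S$ select one of the following
options which applies to it.
\begin{itemize}
\item[(i)] For any $x$: the group $K_x$ is a Moy--Prasad subgroup $G_{y,\nu_x+}$, and $\psi_x=0$.
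\item[(ii)] If $\nu_x=0$: the group $K_x$ is the Iwahori subgroup, and $\psi_x=\mu\in\ft^*$, where
$\exp(2\pi\sqrt{-1}\mu)$ is conjugate to the semisimple part of the monodromy.
\item[(iii)] If $\sigma$ is irreducible isoclinic at $x$: the pair $(K_x,\psi_x)$ is any toral type
attached to this formal connection in \cite{Yi}.
\end{itemize}
Then the points $y$ and the weights $\mu$ can be chosen so that $\cF_{K,\psi}\neq0$.
On the other hand, $\cF_{K,\psi}=0$ whenever some $K_x$ is $G_{y,r+}$ with $r<\nu_x$.
\end{thm}

Irreducibility is used only to find an oper structure on $\sigma$ at the generic point of $X$,
which exists by a theorem of Arinkin \cite{Ar}. Both theorems hold for every connection with such a
structure. By the cyclic vector lemma, this includes all connections when $G=\mathrm{SL}_n$.

\subsection{The method}
A generic oper has \emph{apparent singularities}. These are finitely many points $z\notin S$
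at which $\sigma$ is regular but the oper is not. Following \cite{FGLocal,FrRam}, we insert a
Weyl module at each of them. Localization then gives a $D$-module $\cM$ with an action of the
ring $A$ of functions on a scheme of opers, and $\cF$ is a fiber of $\cM$.

Without apparent singularities, Beilinson and Drinfeld show that the fibers are nonzero by passing to
symbols, because $\gr A$ is then the ring of functions on the Hitchin base. With apparent
singularities this fails. The symbols see only a polynomial subring $A_0\subset A$, and a fiber
over $A_0$ mixes several opers with unrelated monodromy. We have to show that each of them occurs.
On the projective line, this is the kind of completeness statement that arises for Gaudin
models \cite{FFR}.

Our observation is that deep level structure at $S$ makes $A$ a regular domain of the same dimension
as $A_0$. A nonzero $A$-module which is free over $A_0$ is then projective over $A$, so all of its
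fibers are nonzero (Theorem \ref{t:flat}). The level is lowered afterwards by a purely local argument,
based on Yang's categorical Moy--Prasad theory \cite{Yang,RY}.

\subsection{Application to rigid automorphic data}
Fix an Iwahori subgroup or a toral type at each point of $S$. Theorem \ref{t:level} shows that
every connection with the predicted singularities occurs in the corresponding automorphic category.
If this category has only one object, the connection is therefore unique, and it is the eigenvalue of
that object (Corollary \ref{c:rigid}). One does not need to know that the connection is an oper away
from $S$, or to find its equation. The existence statement also covers the non-rigid level structures
on $\mathbb P^1$ with one Iwahori point and one toral point. These appear in the wildly ramified
conjecture of Bezrukavnikov--Boixeda--McBreen--Yun \cite{BBMY}.

\subsection{What remains open}
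We prove existence, and do not describe the whole category of eigensheaves. We do not show that the
complexes $\cF_{K,\psi}$ are holonomic or irreducible, or that they are independent of the generic
oper. For regular singularities, F\ae rgeman obtains much more precise results, including a spectral
decomposition \cite{Fa}.

\subsection{Organization of the article}
In \S\ref{s:opers} we recall opers and localization. In \S\ref{s:flat} we prove faithful flatness,
and in \S\ref{s:hecke} we deduce Theorem \ref{t:exist}. In \S\ref{s:local} we prove the local
statement that lowers the level. In \S\ref{s:level} we prove Theorem \ref{t:level} and give the application.

\subsection*{Notation}
Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup, and let $U_B$ be the unipotent radical
of $B$. Let $\ell$ be the rank, and let $P_1,\dots,P_\ell$ be generators of $\bC[\fg]^G$, of degrees $d_i$.
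Thus $\sum d_i=\dim B$. The curve $X$ has genus $g$ and canonical bundle $\omega$.
We write $\cO=\bC[\![t]\!]$ and $F=\bC(\!(t)\!)$. The loop group is $LG$, its Iwahori subgroup is $I$,
and $I_0$ is the pro-unipotent radical of $I$. The congruence subgroup $K_n$ has Lie algebra $t^n\fg[\![t]\!]$.

All $\hg$-modules are smooth and of critical level. Since $G$ is simply-connected, the critical
twist on $\Bun_D$ comes from a line bundle, and we use it to identify twisted and untwisted
$D$-modules. Hecke functors are normalized as in \cite{BD}.

\section{Opers and localization}\label{s:opers}

\subsection{Local opers}\label{ss:local opers}
An oper $\chi$ on the punctured disk has a unique canonical form
\[
\td+\Big(p_{-1}+\sum_{i=1}^\ell v_i(t)p_i\Big)\td t,\qquad v_i(t)=\sum_jv_{i,j}t^{-j-1}.
\]
By \cite{CK}, the slope of the underlying connection is
\begin{equation}\label{eq:slope}
\nu=\max\Big(\{0\}\cup\Big\{\frac{j+1}{d_i}-1\ \Big|\ v_{i,j}\neq0\Big\}\Big).
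\end{equation}
Let $\Op^{\leq n}$ be the scheme of opers with $v_i\in t^{-nd_i}\cO$ for all $i$.

The Feigin--Frenkel isomorphism \cite{FF} identifies $v_{i,j}$ with an element $S_{i,j}$ of the center of the
completed enveloping algebra of $\hg$. It is a convergent sum of products of at most $d_i$ root or
Cartan vectors, each product having $t$-degree $j+1-d_i$ and weight zero for $T$.
Its symbol is the function on $\fg(\!(t)\!)\td t$ given by the coefficient of $t^{-j-1}$ in $P_i$.

For a compact open subgroup $K\subset G(\cO)$ and a character $\psi$ of $\fk$, write
$\Vac_{K,\psi}$ for the $\hg$-module induced from $\psi$. We omit $\psi$ when it is zero, and put
$\bU_n=\Vac_{K_n}$. The center acts on $\bU_n$ through $\Op^{\leq n}$ \cite[\S3.8]{BD}.
The algebra $U(\fg[t]/t^n)$ acts freely on $\bU_n$ from the right. Hence, for $K\supset K_n$ and
$\psi$ trivial on $\fk_n$,
\begin{equation}\label{eq:Vac from U}
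\Vac_{K,\psi}\simeq\bU_n\otimes^{\mathrm L}_{U(\fk/\fk_n)}\bC_\psi .
\end{equation}

For a dominant weight $\lambda$ of $G$, let $\bV_\lambda$ be the Weyl module induced from the irreducible
representation $V_\lambda$. Let $\Op^\lambda\subset\Op^{\leq1}$ be the closed subscheme of
$\lambda$-regular opers. We use the following facts from \cite[\S2.9]{FGLocal} and \cite{FGWeyl}.
\begin{itemize}
\item[(W1)] An oper whose underlying formal connection is trivial lies in $\Op^\lambda$ for some $\lambda$.
\item[(W2)] The center acts on $\bV_\lambda$ through $\Op^\lambda$.
\item[(W3)] The subscheme $\Op^\lambda$ is the preimage of a smooth connected subvariety of codimension
$\dim B$ under the projection of $\Op^{\leq1}$ to finitely many of its coefficients.
\end{itemize}
In (W3), fixing the residue imposes $\ell$ conditions. On the resulting scheme, the nilpotent part of the
monodromy defines a smooth map to $\check{\mathfrak n}/\check B$, and its vanishing imposes $\dim U_B$ more.

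\subsection{Generic opers}\label{ss:generic}
\begin{thm}[\cite{Ar}]\label{t:Arinkin}
An irreducible $\LG$-connection on $X-S$ has an oper structure over a nonempty open subset.
\end{thm}

Fix such a structure $\chi$ on $\sigma$, defined over $X-S-Z$ for a finite set $Z$ disjoint from $S$.
By (W1), the restriction of $\chi$ to the punctured disk at $z\in Z$ lies in some $\Op^{\lambda_z}$.
Write $\lambda=(\lambda_z)_{z\in Z}$.

Let $D=\sum_{x\in S}n_xx$ with $n_x>\nu_x+1$, and put $d=\deg D$. Throughout, $d$ is assumed
large in terms of $X$, $Z$ and $\lambda$. Put
\[
\Hit_D=\bigoplus_{i=1}^\ell H^0\big(X,\omega(D)^{\otimes d_i}\big).
\]
By Riemann--Roch, its dimension is
\begin{equation}\label{eq:dim Hit}
a:=\dim\Hit_D=(g-1)\dim G+d\dim B .
\end{equation}

Let $\Op_{D+Z}$ be the scheme of opers on $X-S-Z$ which lie in $\Op^{\leq n_x}$ at each $x\in S$ and in
$\Op^{\leq1}$ at each $z\in Z$. It is an affine space over $\Hit_{D+Z}$ \cite[\S3.8]{BD}.
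Let $\Op_{D,\lambda}\subset\Op_{D+Z}$ be the closed subscheme where the restriction to each $z$ lies in
$\Op^{\lambda_z}$, and put
\[
A=\bC[\Op_{D,\lambda}].
\]
The oper $\chi$ is a point of $\Op_{D,\lambda}$. We denote the corresponding one-dimensional $A$-module by $\bC_\chi$.

\subsection{Localization}
Let $\Delta$ be the localization functor of \cite[\S1.2, \S7.14]{BD}. It takes a module over the
Kac--Moody algebras at the points of $S\cup Z$ to its sheaf of coinvariants under $\fg(X-S-Z)$.
Let $\LD$ be the derived functor. It commutes with convolution at each of these points.
Put
\[
M_{D,\lambda}=\bigotimes_{x\in S}\bU_{n_x}\otimes\bigotimes_{z\in Z}\bV_{\lambda_z},
\qquad\cM=\Delta(M_{D,\lambda}).
\]
This is a $D$-module on $\Bun_D$. Since $M_{D,\lambda}$ is an induced module, $\LD(M_{D,\lambda})$ is the
complex of $D$-modules induced from the vector bundle $\cV$ associated with $\bigotimes_zV_{\lambda_z}$.

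For a representation $V$ of $\LG$, let $V_A$ be the associated $A$-family of connections on $X-S-Z$,
given by the universal oper.

\begin{thm}[Beilinson--Drinfeld]\label{t:BD}\mbox{}
\begin{itemize}
\item[(i)] The action on $\cM$ of the centers at the points of $S\cup Z$ factors through $A$.
\item[(ii)] Suppose that $\LD(M_{D,\lambda})$ is concentrated in degree zero. Then over $X-S-Z$ there are isomorphisms
\[
H_V(\cM)\simeq\cM\otimes_AV_A .
\]
They are compatible with tensor products and commute with the endomorphisms of $M_{D,\lambda}$.
\end{itemize}
\end{thm}

This is \cite[\S3.3, \S\S5.4--5.5]{BD}, in the form with level structures given in
\cite[Theorem 8]{Zhu} and \cite{FrRam}. Both parts are proved by inserting the vacuum module at
a moving point of $X-S-Z$. Its center defines an oper on $X-S-Z$, and its convolution with a Satake sheaf is
its twist by the tautological bundle on opers. The modules at $S\cup Z$ are not involved in this
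computation. They only constrain the expansions of the oper, by \S\ref{ss:local opers} and (W2).

\section{Faithful flatness}\label{s:flat}

\subsection{The global nilpotent cone}
Let $\mathcal N_D$ be the stack of pairs $(P,\varphi)$, where $P$ is a $G$-bundle on $X$ and
$\varphi\in H^0(X,\fg_P\otimes\omega(D))$ is nilpotent. The following estimate adapts the classical
one for $D=0$ \cite{Fal,BD,Gi}. For $\mathrm{GL}_n$ it is in \cite{CL}.

\begin{lem}\label{l:nilp}
We have $\dim\mathcal N_D\leq(g-1)\dim G+d\dim U_B$.
\end{lem}

\begin{proof}
Put $L=\omega(D)$. Fix a nilpotent orbit $O$, with Jacobson--Morozov grading $\fg=\bigoplus_j\fg_j$.
Let $Q$ be the parabolic subgroup with Lie algebra $\fq=\fg_{\geq0}$. Suppose that $\varphi$ lies in $O$ at the
generic point of $X$. Then it defines a $Q$-reduction of $P$ there, and this reduction extends to $X$.

So $\mathcal N_D$ is covered by representable maps from the stacks $\mathcal N_O$ of pairs consisting of a
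$Q$-bundle and a section $\varphi$ of $\fg_{\geq2}\otimes L$ which lies generically in the open $Q$-orbit.
Here and below, a representation of $Q$ also denotes the associated vector bundle. Over a chart of finite type, these stacks are countable unions of schemes of finite type. It is therefore enough to bound $\dim\mathcal N_O$.

The deformation complex of $\mathcal N_O$ is $\ad\,\varphi:\fq\to\fg_{\geq2}\otimes L$.
This map is generically surjective, so the second hypercohomology vanishes. Thus $\mathcal N_O$ is smooth.
Since $\deg\fg_0=0$, Riemann--Roch gives its dimension as
\[
-\deg\fg_1+\dim\fg_{\geq2}\cdot\deg L+(g-1)(\dim\fg_0+\dim\fg_1).
\]
The map $\ad\,\varphi:\fg_{-1}\to\fg_1\otimes L$ is generically bijective, and $\fg_{-1}$ is dual to $\fg_1$.
Hence $-\deg\fg_1\leq\frac12\dim\fg_1\cdot\deg L$. Now
\[
\dim O=2\dim\fg_{\geq2}+\dim\fg_1=\dim\fg-\dim\fg_0-\dim\fg_1,
\]
and $\deg L=2g-2+d$. We obtain
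$\dim\mathcal N_O\leq(g-1)\dim G+\frac d2\dim O$. Finally, $\dim O\leq2\dim U_B$.
\end{proof}

\subsection{Freeness over a polynomial ring}
The cotangent stack of $\Bun_D$ classifies bundles trivialized along $D$, together with a section of
$\fg_P\otimes\omega(D)$. The polynomials $P_i$ define the Hitchin map $T^*\Bun_D\to\Hit_D$.

Fix $x_0\in S$. The Laurent coefficients at $x_0$ span the dual space of $\Hit_D$.
So we can choose $a$ of the operators $S_{i,j}$ at $x_0$ whose symbols $h_1,\dots,h_a$ form a system of
linear coordinates on $\Hit_D$. Let $A_0$ be the polynomial ring on these operators.
By Theorem \ref{t:BD}(i), it acts on $\cM$ through a homomorphism $A_0\to A$.

A \emph{chart} will mean a smooth map $U\to\Bun_D$ from a nonempty connected affine scheme, such that $\cV$ and
the relative tangent bundle are trivial on $U$.

\begin{lem}\label{l:free}
The complex $\LD(M_{D,\lambda})$ is concentrated in degree zero. For every chart $U$, the space
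$\Gamma(U,\cM)$ is a nonzero free $A_0$-module.
\end{lem}

\begin{proof}
Let $e$ be the relative dimension of the chart, and put $T_U=T^*\Bun_D\times_{\Bun_D}U$.
This is the subscheme of $T^*U$ defined by $e$ fiberwise linear functions $f_1,\dots,f_e$.
Lift $h_1,\dots,h_a$ from $T_U$ to homogeneous functions on $T^*U$.

The common zero locus of these $e+a$ functions is smooth over $\mathcal N_D$, of relative dimension
$d\dim G+e$. We have $\dim U=(g-1+d)\dim G+e$. By Lemma \ref{l:nilp} and \eqref{eq:dim Hit}, the
codimension of the zero locus in $T^*U$ is therefore at least
\[
(g-1)\dim G+d\dim B+e=a+e .
\]
The ring $\bC[T^*U]$ is Cohen--Macaulay and the functions are homogeneous of positive degree.
So $f_1,\dots,f_e,h_1,\dots,h_a$ is a regular sequence.

The restriction of $\LD(M_{D,\lambda})$ to $U$ is computed by the relative Spencer complex with terms
$\cD_U\otimes\bigwedge^\bullet T_{U/\Bun_D}\otimes\cV$. For the order filtration, its associated graded is a direct sum of
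copies of the Koszul complex of $f_1,\dots,f_e$. This proves the first assertion. It also shows that
\[
\gr\,\Gamma(U,\cM)\simeq\bC[T_U]\otimes\bigotimes_zV_{\lambda_z}.
\]

The generators of $A_0$ act on this graded module as multiplication by $h_1,\dots,h_a$.
These form a regular sequence and the grading is bounded below. So the graded module is free over
$\bC[h_1,\dots,h_a]$. Any lift of a homogeneous basis is an $A_0$-basis of $\Gamma(U,\cM)$.
\end{proof}

\subsection{The scheme of opers}
\begin{lem}\label{l:regular}
The ring $A$ is a finitely generated regular domain of dimension $a$.
\end{lem}

\begin{proof}
For each $z\in Z$, take the finitely many coefficients that occur in (W3). Together they define an
affine-linear map from $\Op_{D+Z}$ to an affine space. Its linear part takes finite jets at $Z$ of sections
of the line bundles $\omega(D+Z)^{\otimes d_i}$. This map is surjective because $d$ is large.

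By (W3), $\Op_{D,\lambda}$ is the preimage of a smooth connected variety of codimension $|Z|\dim B$.
So it is smooth and connected. Its dimension is $\dim\Hit_{D+Z}-|Z|\dim B$, which equals $a$ by
\eqref{eq:dim Hit}.
\end{proof}

\subsection{From freeness to projectivity}
\begin{lem}\label{l:algebra}
Let $A_0\to A$ be a homomorphism from a polynomial ring over $\bC$ to a finitely generated regular domain of
the same dimension. Let $E$ be a nonzero $A$-module which is free over $A_0$. Then $A$ is finite over
$A_0$, and $E$ is a projective and faithfully flat $A$-module.
\end{lem}

\begin{proof}
The ring $A_0$ acts faithfully on $E$, so it embeds in $A$. The dimensions agree, so the extension of
fraction fields is finite. In particular, every nonzero element of $A$ divides a nonzero element of $A_0$.
Hence $E$ is torsion-free over $A$.

Choose $0\neq v\in E$. Then $Av\simeq A$ is an $A_0$-submodule of $E$ of finite rank.
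Finitely many of its elements span it over the fraction field, and these involve only finitely many
vectors of a basis of $E$. So $Av$ lies in the span of those vectors. It follows that $A$ is finite
over $A_0$.

As $A$ is regular, it is projective over $A_0$, and $A^\vee=\Hom_{A_0}(A,A_0)$ is an invertible $A$-module.
Let $E'$ be any $A$-module which is projective over $A_0$. The $A$-module
\[
\Hom_{A_0}(A,E')\simeq A^\vee\otimes_{A_0}E'
\]
is projective. The natural $A$-linear map $E'\to\Hom_{A_0}(A,E')$ is split over $A_0$ by evaluation at $1$.
So it is injective, and its cokernel is again projective over $A_0$.

Start with $E'=E$ and repeat this $\dim A$ times. We see that $E$ is a syzygy of order $\dim A$.
This is the global dimension of $A$, so $E$ is projective.

The trace ideal of a nonzero projective module is nonzero and idempotent. In a Noetherian domain it must
be the unit ideal. Hence $E/\fm E\neq0$ for every maximal ideal $\fm$ of $A$.
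\end{proof}

Lemmas \ref{l:free}, \ref{l:regular} and \ref{l:algebra} together give the main result of this section.

\begin{thm}\label{t:flat}
For every chart $U$, the $A$-module $\Gamma(U,\cM)$ is projective and faithfully flat.
\end{thm}

\section{The Hecke eigensheaf}\label{s:hecke}

\subsection{Away from the apparent singularities}
Define
\[
\cF=\cM\otimes_A\bC_\chi .
\]
This is a coherent $D$-module on $\Bun_D$. By Theorem \ref{t:flat} it is nonzero on every chart.
It is a quotient of $\cM\otimes_{A_0}\bC_\chi$. By the proof of Lemma \ref{l:free}, its singular support
therefore lies in the zero fiber of the Hitchin map.

Choose a finite resolution of $\bC_\chi$ by finitely generated projective $A$-modules.
As $\cM$ is flat, tensoring with $\cM$ gives a resolution of $\cF$ by direct summands of finite sums of copies of $\cM$.
Theorem \ref{t:BD}(ii) applies by Lemma \ref{l:free}, and we apply it to each term of the resolution.
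Using flatness again, we get isomorphisms
\begin{equation}\label{eq:eigen}
H_V(\cF)\simeq\cF\boxtimes V_\sigma\qquad\text{over }X-S-Z .
\end{equation}
They are compatible with tensor products, and they commute with the right action of $\fg(\cO_D)$ on $\cF$.

\subsection{Across the apparent singularities}
Put $C=X-S$. Call a $D$-module on $\Bun_D\times C$ \emph{relatively coherent} if it is coherent over
$\cD_{\Bun_D}\boxtimes\cO_C$. This property passes to $D$-submodules and quotients.

\begin{lem}\label{l:relative}\mbox{}
\begin{itemize}
\item[(i)] A relatively coherent $D$-module supported over a finite subset of $C$ is zero.
\item[(ii)] The cohomology sheaves of $H_V(\cF)$ are relatively coherent.
\end{itemize}
\end{lem}

\begin{proof}
(i) Work on a chart, near a point of $C$ with local coordinate $t$. The module is finitely generated over a ring in which
$t$ is central, so it is killed by some $t^k$. If $k>0$, it is also killed by $[\partial_t,t^k]=kt^{k-1}$.
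By descending induction it is killed by $1$.

(ii) Restrict the Hecke correspondence to the support of the Satake sheaf of $V$. It has two maps to
$\Bun_D\times C$, both compatible with the projection to $C$. Locally in the smooth topology, the first is a
trivial fibration whose fiber is a union of Schubert varieties. In such a trivialization, the sheaf to be pushed forward is the
external product of $\cF$, $\cO_C$ and the Satake sheaf. So it is coherent over the differential operators relative to $C$.
The second map is proper, and proper direct image preserves relative coherence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exist}]
It remains to extend \eqref{eq:eigen} over $Z$. In nonzero degrees, the cohomology sheaves of $H_V(\cF)$ are
supported over $Z$. They vanish by Lemma \ref{l:relative}. By the same lemma, neither $H_V(\cF)$ nor
$\cF\boxtimes V_\sigma$ has a nonzero submodule supported over $Z$.

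Thus \eqref{eq:eigen} embeds both sheaves in the direct image of their common restriction to $C-Z$.
The sum of the two images is relatively coherent, and its quotient by either of them is supported over $Z$.
By Lemma \ref{l:relative}(i), the two images coincide. So \eqref{eq:eigen} extends uniquely to $C$.

The compatibilities with tensor products and with $\fg(\cO_D)$ are equalities of maps between sheaves which are
torsion-free over $C$ or $C\times C$. They hold away from $Z$, so they hold everywhere.
\end{proof}

\section{Lowering the level}\label{s:local}

This section is local. We use DG categories with a strong action of $LG$ at the critical level, which
we call \emph{$LG$-categories}. All categories are cocomplete and all functors are continuous.
From now on $\gmod$ is the renormalized derived category of $\hg$-modules. The center acts on its identity
functor, compatibly with $LG$. See \cite{Be,Ra}, and \cite[\S\S2--3]{RY} for a summary.

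\subsection{Recollection on categorical Moy--Prasad theory}\label{ss:cat}
Let $\mathbf C$ be an $LG$-category. Let $K$ be a pro-unipotent compact open subgroup with a character $\psi$.
The equivariant objects form a full subcategory $\mathbf C^{K,\psi}$, and the averaging functor onto it commutes
with all $LG$-equivariant functors. The category $\gmod^{K,\psi}$ is generated by the compact object $\Vac_{K,\psi}$.

Suppose that $K'$ is normal in $K$, with quotient a vector group $W$. By Fourier transform, $D$-modules on $W^*$ act on
$\mathbf C^{K'}$, and the fiber over $\xi\in W^*$ is $\mathbf C^{K,\xi}$. We use two standard facts.
\begin{itemize}
\item[(C1)] An object $M\in\gmod^{K'}$ is supported on a closed subset $\Omega\subset W^*$ if and only if the
$\Sym\,W$-module $\Ext^\bullet(\Vac_{K'},M)$ is set-theoretically supported on $\Omega$.
\item[(C2)] Suppose that a compact open subgroup normalizes $K$ and $K'$ and acts transitively on a closed subset $\Omega\subset W^*$.
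If $\mathbf C^{K'}$ has a nonzero object supported on $\Omega$, then $\mathbf C^{K,\xi}\neq0$ for every $\xi\in\Omega$.
\end{itemize}
Fact (C2) holds because an equivariant category over a homogeneous space is induced from any of its fibers.

For a point $y$ of the standard apartment and $r>0$, put $W_{y,r}=\fg_{y,r}/\fg_{y,r+}$.
We identify $W_{y,r}^*$ with the space of elements of $\fg(F)$ which are homogeneous of degree $-r$ for the
grading defined by $y$. An element is unstable for the reductive quotient of $G_{y,0}$ if and only if
it is nilpotent \cite{Vi}.

\begin{thm}[{\cite[\S3]{Yang}, \cite[\S2]{RY}}]\label{t:Yang}
Let $\mathbf C$ be a nonzero $LG$-category. Then $\mathbf C^{I_0}\neq0$, or there are $y$ and $r>0$ such that
$\mathbf C^{G_{y,r+}}$ is not supported on the unstable locus of $W_{y,r}^*$.
\end{thm}

The subgroups involved are determined by rational inequalities, so we may take $y$ and $r$ rational.
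Using the affine Weyl group, we may also take $y$ in the closed fundamental alcove.

The next lemma is the degree count used in \cite{CK,Yang,Yi}.

\begin{lem}\label{l:leading}
Let $r\geq0$. If $j+1>d_i(1+r)$, then $S_{i,j}$ acts by zero on $\Vac_{G_{y,r+}}$.
If $r>0$ and $j+1=d_i(1+r)$, it acts as the element $t^{d_ir}P_i|_{W_{y,r}^*}$ of $\Sym\,W_{y,r}$.
\end{lem}

\begin{proof}
Write $S_{i,j}$ as a sum of monomials whose factors are ordered by increasing $y$-degree.
Each monomial has at most $d_i$ factors and total degree $j+1-d_i$. It kills the generating vector unless all
of its factors have degree at most $r$. In the first case this is impossible.
In the second case it forces exactly $d_i$ factors, all of degree $r$. So only the symbol contributes.
\end{proof}

When $d_ir$ is not an integer, $P_i$ vanishes identically on $W_{y,r}^*$.

\subsection{Recollection on toral types}\label{ss:toral}
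Let $\nabla$ be an irreducible formal connection which is \emph{isoclinic}, meaning that its leading term is regular
semisimple. Write its slope as $N/m$ in lowest terms. We recall the construction in \cite[\S\S6--7]{Yi}.

There is a point $y_0$ of the closed fundamental alcove whose grading has the form
$\fg(F)=\widehat\bigoplus_i\,\fg_iu^i$, where $u^m=t$ and $\fg=\bigoplus_{i\in\mathbb Z/m}\fg_i$.
Put $P(i)=G_{y_0,i/m}$, with Lie algebra $\fp(i)$. The leading term of $\nabla$ corresponds to a regular semisimple element
$Y\in\fg_{-N}$, which we also regard as a character of $P(N)/P(N+1)$.
The centralizer of $Yu^{-N}$ in $G(F)$ is an elliptic maximal torus, and $y_0$ is the only point of its building.

Write $\fg=\ft_Y\oplus\tau$, where $\ft_Y$ is the centralizer of $Y$ and $\tau$ is the sum of its root spaces.
The pairing
\begin{equation}\label{eq:pairing}
\tau_i\times\tau_{N-i}\to\bC,\qquad(b,b')\mapsto\langle Y,[b,b']\rangle,
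\end{equation}
is perfect. If $N$ is even, let $\fm\subset\tau_{N/2}$ be a Lagrangian subspace with $[\fm,\fm]\subset\tau_N$.
If $N$ is odd, put $\fm=0$. Define $J^+\subset J$ by
\[
\fj^+=\fp(N+1)+\sum_{N/2<i\leq N}\tau_iu^i+\fm u^{N/2},\qquad
\fj=\fj^++\sum_{1\leq i\leq N}\ft_{Y,i}u^i .
\]
Then $J^+$ is normal in $J$, and $\bj=\fj/\fj^+$ is abelian. We need one result from \cite{Yi}.
\begin{itemize}
\item[(Y)] The operators $S_{i,j}$ with $(d_i-1)N<m(j+1-d_i)\leq d_iN$ act on $\Vac_{J^+}$ through
$\Sym\,\bj$. The corresponding coefficients $v_{i,j}$ are the same for all opers on $\nabla$.
Exactly one character $\phi$ of $\bj$ restricts to $Y$ on $\ft_{Y,N}u^N$ and takes the value $v_{i,j}$ on each of these operators.
\end{itemize}
The pair $(J,\phi)$ is the toral type attached to $\nabla$ and to the choices of $Y$ and $\fm$.

\subsection{A non-vanishing statement}
Fix a local oper $\chi$ of slope $\nu$, an integer $n>\nu+1$, and an integer $b\geq0$.
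For a $\hg$-module $M$, let $\Kos(M)$ be the Koszul complex on $M$ of the finitely many central elements
\begin{equation}\label{eq:Kos}
S_{i,j}-v_{i,j}(\chi),\qquad1\leq i\leq\ell,\quad-b\leq j<nd_i .
\end{equation}
Let $\bM_\mu=\Vac_{I,\mu}$ be the Verma module of highest weight $\mu$.

\begin{prop}\label{p:lower}
Let $\Phi:\gmod\to\mathbf D$ be an $LG$-equivariant functor with $\Phi(\Kos(\bU_n))\neq0$.
\begin{itemize}
\item[(i)] There is a point $y$ of the closed fundamental alcove with $\Phi(\Kos(\Vac_{G_{y,\nu+}}))\neq0$.
\item[(ii)] If $\nu=0$, then $\Phi(\Kos(\bM_\mu))\neq0$ for some $\mu$ such that $\exp(2\pi\sqrt{-1}\mu)$ is
conjugate to the semisimple part of the monodromy of $\chi$.
\item[(iii)] If the connection underlying $\chi$ is irreducible isoclinic, then $\Phi(\Kos(\Vac_{J,\phi}))\neq0$
for every toral type $(J,\phi)$ attached to it.
\end{itemize}
\end{prop}

The proof of (iii) is a categorical form of the usual argument which refines a minimal type to a supercuspidal type,
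as in \cite{Ad,Kim}.

\begin{proof}
Let $\cC\subset\gmod$ be the smallest $LG$-stable subcategory containing $\Kos(\bU_n)$.
Let $\cE\subset\mathbf D$ be the subcategory generated by $\Phi(\cC)$. It is a nonzero $LG$-category.

For $j\geq-b$, the element $S_{i,j}-v_{i,j}(\chi)$ acts by zero on $\Kos(\bU_n)$ in the derived category.
The center commutes with convolution. Hence:
\begin{itemize}
\item[$(*)$] For $j\geq-b$, the element $S_{i,j}-v_{i,j}(\chi)$ acts locally nilpotently on $\Ext^\bullet(Q,M)$,
whenever $Q$ is compact and $M\in\cC$.
\end{itemize}

Let $K$ be pro-unipotent. Since averaging commutes with $\Phi$, the category $\cE^{K,\psi}$ is generated by
$\Phi(\cC^{K,\psi})$. In particular, vanishing and support conditions pass from $\cC$ to $\cE$.
By $(*)$, a nonzero object of $\gmod^{K,\psi}$ on which the elements \eqref{eq:Kos} are locally nilpotent in this sense
is not orthogonal to $\Kos(\Vac_{K,\psi})$. So $\cC^{K,\psi}$ lies in the subcategory generated by this compact object.
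We conclude that
\begin{equation}\label{eq:implication}
\cE^{K,\psi}\neq0\quad\Longrightarrow\quad\Phi(\Kos(\Vac_{K,\psi}))\neq0 .
\end{equation}

(i) Suppose that $0\leq r<\nu$. By \eqref{eq:slope}, there is a pair $(i,j)$ with $j+1>d_i(1+r)$ and $v_{i,j}(\chi)\neq0$.
Lemma \ref{l:leading} and $(*)$ show that $\cC^{G_{y,r+}}=0$, so $\cE^{G_{y,r+}}=0$.

Suppose that $r>\nu$. Then $v_{i,j}(\chi)=0$ whenever $j+1=d_i(1+r)$. By Lemma \ref{l:leading}, $(*)$ and (C1),
the category $\cE^{G_{y,r+}}$ is supported on the nilpotent elements of $W_{y,r}^*$.

Now apply Theorem \ref{t:Yang} to $\cE$. If $\nu=0$, it gives $\cE^{I_0}\neq0$, and $I_0=G_{y,0+}$ for $y$ inside the alcove.
If $\nu>0$, it gives $\cE^{G_{y,\nu+}}\neq0$ for some $y$. In both cases (i) follows from \eqref{eq:implication}.

(ii) We have just seen that $\Phi(\Kos(\Vac_{I_0}))\neq0$. The algebra $\Sym\,\ft$ acts freely on $\Vac_{I_0}$,
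and the fiber at $\mu$ is $\bM_\mu$. The operators $S_{i,d_i-1}$, which give the residue of an oper, act through
generators of the $\rho$-shifted Weyl group invariants in $\Sym\,\ft$ \cite[\S7]{FGLocal}.

So $\Sym\,\ft$ acts on $\Phi(\Kos(\Vac_{I_0}))$ with support in the finite set of weights $\mu$ for which $-\mu-\rho$
represents the residue of $\chi$. The derived fiber at one of these weights is nonzero, and it is $\Phi(\Kos(\bM_\mu))$.
For such a weight, the semisimple part of the monodromy is conjugate to $\exp(2\pi\sqrt{-1}\mu)$.

(iii) We proceed in three steps.

\emph{Step 1: $\cE^{P(N),Y}\neq0$.}
By the proof of (i), $\cE^{G_{y,\nu+}}\neq0$ for some rational $y$. By Lemma \ref{l:leading}, $(*)$ and (C1),
this category is supported on the set $\Omega$ of elements $\xi\in W_{y,\nu}^*$ with $P_i(\xi)=P_i(Yu^{-N})$ for all $i$.
These elements are regular semisimple, so $\Omega$ is a finite union of closed orbits of the reductive quotient of
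$G_{y,0}$ \cite{Vi}. By (C2), $\cE^{G_{y,\nu},\xi}\neq0$ for some $\xi\in\Omega$.

The elements $\xi$ and $Yu^{-N}$ of $\fg(F)$ have the same invariants. Tori over $F$ have trivial Galois
cohomology, so some $\gamma\in G(F)$ conjugates the first to the second.
After a ramified extension of $F$, conjugation by $t^y$ moves $y$ to the origin and turns $\xi$ into a scalar multiple of
a constant regular semisimple element. So $y$ lies in the building of the centralizer of $\xi$.
Therefore $\gamma y=y_0$, and $\gamma$ carries $(G_{y,\nu},\xi)$ to $(P(N),Y)$.

\emph{Step 2: enlarging the subgroup.}
For $N/2<i\leq N$, let $H_i$ be the subgroup with Lie algebra
\[
\fh_i=\fp(N)+\sum_{i\leq k<N}\tau_ku^k .
\]
If $N$ is even, also put $\fh_{N/2}=\fh_{N/2+1}+\fm u^{N/2}$.
Let $K'$ be the kernel of $Y$ on $P(N)$. Each $H_i/K'$ is a vector group.
Extend $Y$ to $\fh_i$ by zero on the new summands. We show by descending induction that $\cE^{H_i,Y}\neq0$.
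The case $i=N$ is Step 1.

Let $i<N$, and let $\Omega_i$ be the affine space of characters of $H_i$ which agree with $Y$ on $H_{i+1}$.
By induction, $\cE^{K'}$ has a nonzero object supported on $\Omega_i$. We have
\[
[\fp(N-i),\fh_i]\subset\fp(N),\qquad[\fp(N-i),\fh_{i+1}]\subset\fp(N+1).
\]
So $P(N-i)$ normalizes $H_i$ and $K'$, and acts on $\Omega_i$ by translations. These translations are given by the pairing
\eqref{eq:pairing}. As the pairing is perfect, the action is transitive. By (C2), $\cE^{H_i,Y}\neq0$.

\emph{Step 3: the character $\phi$.}
The last subgroup in Step 2 is $J^+P(N)$, and $Y$ is trivial on $J^+$. So $\cE^{J^+}$ has a nonzero object supported on
the characters of $\bj$ which restrict to $Y$. By (Y), $(*)$ and (C1), this object is supported at the single
point $\phi$. Hence $\cE^{J,\phi}\neq0$, and we apply \eqref{eq:implication}.
\end{proof}

\section{Eigensheaves with prescribed level}\label{s:level}

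\subsection{Proof of Theorem \ref{t:level}}
The complex $\cF_{K,\psi}$ in \eqref{eq:FK} is represented by the Chevalley complex of $\fk/\fk_D$ with coefficients in
$\cF$. Its terms are finite sums of copies of $\cF$, and its differentials commute with the isomorphisms
\eqref{eq:eigen}. So it is a Hecke eigensheaf with eigenvalue $\sigma$. We have to decide when it is nonzero.

Let $\chi_x$ be the restriction of $\chi$ to the punctured disk at $x$. Choose $b$ so large that the elements \eqref{eq:Kos}
for $\chi_x$, as $x$ runs over $S$, generate the maximal ideal of $\chi$ in $A$. This is possible because a global oper
in $\Op_{D+Z}$ is determined by finitely many of its coefficients at one point.

Let $\Kos(A)$ be the Koszul complex of all these elements on $A$. In the regular local ring at $\chi$, an invertible
linear change turns them into a regular system of parameters followed by zeros. Hence $\Kos(A)$ is
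quasi-isomorphic to a nonzero finite sum of shifts of $\bC_\chi$. By \eqref{eq:Vac from U} and Theorem \ref{t:flat},
the complex
\begin{equation}\label{eq:global Kos}
\LD\Big(\bigotimes_{x\in S}\Kos(\Vac_{K_x,\psi_x})\otimes\bigotimes_{z\in Z}\bV_{\lambda_z}\Big)
\end{equation}
is therefore a nonzero finite sum of shifts of $\cF_{K,\psi}$. In particular, it vanishes if and only if $\cF_{K,\psi}$ does.

For $K=K_D$, the complex \eqref{eq:global Kos} is nonzero by Theorem \ref{t:exist}. Fix $x\in S$, and keep the complexes at the other
points unchanged. Then $\LD$ is an $LG$-equivariant functor from $\gmod$ at $x$ to $D$-modules on the stack of
bundles with full level structure at $x$ and the given level structure elsewhere.
By Proposition \ref{p:lower}, we can replace $\bU_{n_x}$ by a module $\Vac_{K_x,\psi_x}$ of the selected kind,
and \eqref{eq:global Kos} stays nonzero. The inequality $n_x>\nu_x+1$ ensures that $K_x\supset K_{n_x}$.
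Treating the points of $S$ one after another proves the first assertion.

Finally, suppose that $K_x=G_{y,r+}$ with $r<\nu_x$. By \eqref{eq:slope} and Lemma \ref{l:leading}, one of the elements
\eqref{eq:Kos} acts on $\Vac_{K_x}$ as a nonzero scalar. So $\Kos(\Vac_{K_x})$ is acyclic, and $\cF_{K,\psi}=0$.
\qed

\subsection{Application to rigid automorphic data}
Write $S=S_0\sqcup S_1$, with $S_1$ nonempty. At each point of $S_0$ take the Iwahori subgroup. At each $x\in S_1$ take a
toral type $(J_x,\phi_x)$, attached to a formal connection $\nabla_x$. Let $\mathcal A$ be the derived category of $D$-modules
on the moduli stack of bundles which are equivariant for these data.

Let $\Sigma$ be the set of isomorphism classes of $\LG$-connections on $X-S$ which have regular singularities with unipotent monodromy at
$S_0$, and formal type $\nabla_x$ at each $x\in S_1$.

\begin{cor}\label{c:rigid}\mbox{}
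\begin{itemize}
\item[(i)] Every $\sigma\in\Sigma$ is the eigenvalue of a nonzero Hecke eigensheaf in $\mathcal A$.
\item[(ii)] Suppose that $\mathcal A$ is equivalent to the derived category of vector spaces. Then $\Sigma$ has at most one element.
If $\sigma\in\Sigma$, then the Hecke functors act on $\mathcal A$ by tensoring with the local systems $V_\sigma$.
\end{itemize}
\end{cor}

\begin{proof}
(i) The connection $\sigma$ is irreducible, because it is already irreducible at a point of $S_1$. Apply Theorem \ref{t:level}.
At a point of $S_0$, the weight $\mu$ satisfies $\exp(2\pi\sqrt{-1}\mu)=1$ in $\LG$, so it is a character of $T$.
Twisting by the corresponding line bundle, which commutes with the Hecke functors on $X-S$, makes the eigensheaf Iwahori-equivariant.

(ii) The Hecke functor $H_V$ is tensoring with a complex $E_V$ on $X-S$. The eigensheaf in (i) corresponds to a complex of
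vector spaces with nonzero finite-dimensional cohomology. Let $W$ be one of its nonzero cohomology groups.
Comparing cohomological degrees shows that $E_V$ lies in degree zero, and we get isomorphisms
\[
E_V\otimes W\simeq V_\sigma\otimes W
\]
compatible with tensor products. This compatibility makes their matrix entries commuting endomorphisms of $W$.
A common eigenvector gives an isomorphism of tensor functors $E_V\simeq V_\sigma$. The functor $E$ does not depend on
$\sigma$, so $\sigma$ is unique.
\end{proof}

\begin{rem}
The hypothesis of (ii) holds for the Kloosterman data of \cite{HNY} and the Airy data of \cite{JKY}.
For these, the corollary recovers the identification of the eigenvalues in \cite{Zhu} and \cite{Yi}, together with their
physical rigidity. The only input needed about the connection is that one exists with the given singularities.
Part (i) holds on every curve and for every slope, whether or not the data are rigid.
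\end{rem}

\end{document}
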